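# Global solutions of 1D quasilinear Klein–Gordon equations and of the Euler–Poisson system for small non-localized data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider general quasilinear Klein–Gordon equations on the line, quadratic terms included, with data of size $\epsilon$ in a high unweighted Sobolev space. Under Delort's null condition we prove that the lifespan is at least $c\epsilon^{-8}$; the best previous bound was $c\epsilon^{-4}$. If the resonant cubic interaction is also defocusing, the solution is global, stays of size $\epsilon$, and tends to zero uniformly. This proves the two non-localized data conjectures of Ifrim and Tataru for these equations, at high regularity. We also prove global regularity for the 1D Euler–Poisson system for electrons, with no weight on the data.

## 1. Introduction

We study real solutions on $\mathbb R_t\times\mathbb R_x$ of
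$$u_{tt}-u_{xx}+u=F:=g_1(\mathbf u)u_{tx}+g_2(\mathbf u)u_{xx}+f(\mathbf u),\qquad \mathbf u=(u,u_t,u_x),\tag{1.1}$$
where $g_1,g_2,f$ are smooth, $g_i(0)=0$ and $f=O(|\mathbf u|^2)$. We put $\epsilon=\|u(0)\|_{H^{s+1}}+\|u_t(0)\|_{H^s}$.

### Previous results

*Decaying data.* For cubic or semilinear quadratic $F$ and rapidly decaying data, the lifespan is at least $e^{c/\epsilon^2}$ [MTT], and blow-up can occur [KT]. Delort [D2] found a null condition giving global existence for compactly supported data. For cubic $F$, Stingo [St] replaced compact support by a weight $\langle x\rangle$. Guo, Han and Zhang [GHZ] proved global existence for the Euler–Poisson system with adiabatic exponent 3, also with the weight $\langle x\rangle$. Hou, Tao and Yin [HTY] obtained almost global existence for semilinear $F$ with the weight $\langle x\rangle^{1/2+}$. They expected global existence for Euler–Poisson with that weight.

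*No weight.* Delort [D1] obtained the lifespan $\epsilon^{-4}|\log\epsilon|^{-6}$ for a class of semilinear equations. The best known bound for (1.1) is $c\epsilon^{-4}$, due to Hou–Yin [HY] and Huang–Ifrim–Tataru [HIT].

*The conjectures.* Ifrim and Tataru conjectured that small non-localized data give global dispersive solutions for 1D defocusing cubic flows, and lifespan $\epsilon^{-8}$ for conservative ones; see [IPT, §1.1] for a recent account. They proved results of this kind for semilinear and quasilinear Schrödinger flows [IT1, IT2, IT3], and for semilinear flows with general dispersion relations, including half Klein–Gordon waves [IT4]. These results concern cubic equations with phase rotation symmetry. Equation (1.1) is quadratic and quasilinear and has no such symmetry.

### New results

Let $\omega(\xi)=\sqrt{1+\xi^2}$, $\theta=\xi x-\omega(\xi)t$ and $\mathbf e=e^{i\theta}$. Let $F_2,F_3$ be the symmetric multilinear differential expressions giving the quadratic and cubic Taylor terms of $F$. Set
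$$u^{(1)}=\mathbf e+\bar{\mathbf e},\qquad u^{(2)}=2F_2(\mathbf e,\bar{\mathbf e})-\tfrac13F_2(\mathbf e,\mathbf e)-\tfrac13F_2(\bar{\mathbf e},\bar{\mathbf e}).$$
Define $-\Gamma(\xi)$ to be the coefficient of $\mathbf e$ in $2F_2(u^{(1)},u^{(2)})+F_3(u^{(1)},u^{(1)},u^{(1)})$. It is a polynomial of degree at most 6 in $(\xi,\omega)$. Reality of $\Gamma$ is Delort's null condition: the resonant self-interaction of a wave changes only its phase. Direct computation gives two examples:

- If $F=a_2u^2+a_3u^3$, then $\Gamma=-\frac{10}3a_2^2-3a_3$.
- If $F=\partial_x\Sigma(u_x)$ with $\Sigma(z)=O(z^2)$, then $\Gamma=\frac23\Sigma''(0)^2\xi^6+\frac12\Sigma'''(0)\xi^4$.

Throughout, $s\ge s_0$ is an integer, where $s_0$ is a large absolute constant.

**Theorem 1.** *Assume one of the following:*

- **(D0)** $\Gamma(\xi)>0$ *for all* $\xi\in\mathbb R$;
- **(D1)** $F=\partial_x\Sigma(u_x)$ *with* $\Sigma(z)=O(z^2)$ *and* $\Sigma'''(0)>0$.

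*If $\epsilon$ is small enough, (1.1) has a unique global solution $(u,u_t)\in C(\mathbb R;H^{s+1}\times H^s)$. For $k\le s/2$,*
$$\|(u,u_t)\|_{L^\infty_t(H^{s+1}\times H^s)}+\|(u,u_t)\|_{L^6_tW^{k,\infty}_x}\lesssim\epsilon.\tag{1.2}$$
*Moreover $\|(u,u_t)(t)\|_{W^{s-1,\infty}}\to0$ as $|t|\to\infty$.*

**Theorem 2.** *If $\Gamma$ is real and $\epsilon$ is small enough, the solution exists and is $O(\epsilon)$ in $H^{s+1}\times H^s$ for $|t|\le c\epsilon^{-8}$. The bound (1.2) holds on each subinterval of length $\epsilon^{-6}$.*

**Corollary 3.** *Consider the Euler–Poisson system*
$$n_t+(nv)_x=0,\qquad v_t+vv_x+p(n)_x/n=-E,\qquad E_x=1-n,$$
*where $p$ is smooth, $p'(1)=1$ and $p'''(1)+6p''(1)+6>0$. This includes $p=n^\gamma/\gamma$ for every $\gamma\ge1$. Small data $(E,v)(0)\in H^{s+1}\times H^s$ give a global solution that stays small in that space, and $\|(n-1,v,E)(t)\|_{L^\infty}\to0$ as $|t|\to\infty$.*

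In (D0) and in Theorem 2, no conservation law is assumed and the terms of degree at least 4 are arbitrary. A sign condition is needed in Theorem 1. Indeed, sine-Gordon has $\Gamma=-1/2$ and has breathers of norm $\epsilon$ and amplitude about $\epsilon^2$. These also show that the length $\epsilon^{-6}$ in Theorem 2 is optimal. We do not optimize $s_0$, and we do not prove that $\epsilon^{-8}$ is optimal.

### Method

The overall strategy is that of Ifrim and Tataru [IT1–IT4]: corrected density–flux identities, interaction Morawetz estimates (see also [PV]), a bootstrap of $L^6$ and bilinear bounds with frequency envelopes, and iteration over intervals of length $\epsilon^{-6}$. We also use Shatah's normal forms [Sh] and the idea of modified energies [HITW, HIT].

To treat (1.1) we construct two families of almost conserved currents. The first comes from a normal form that loses derivatives but exhibits the defocusing sign (§4). The second loses no derivatives (§5), and we obtain its key cancellation by testing on Stokes waves. In case (D1), $\Gamma$ vanishes at $\xi=0$. We handle this by keeping a factor $\partial_x$ on every input of the nonlinearity.

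## 2. Algebraic preliminaries

An exponent written $C$ is an absolute constant, independent of $s$. We take $s_0$ much larger than all such exponents. Implicit constants may depend on $F$ and $s$. From now on $\Gamma$ is real.

The letters $\lambda,\mu,\nu$ denote dyadic numbers $\ge1$. The Littlewood–Paley projection $P_\lambda$ has an even symbol $\chi_\lambda$ supported in $\lambda/2\le|\xi|\le2\lambda$ (in $|\xi|\le2$ if $\lambda=1$). We write $\varphi_\lambda=P_\lambda\varphi$, $\varphi^h=\varphi(\cdot+h)$, $D=-i\partial_x$ and $\Lambda=\omega(D)$.

In case (D1) of Theorem 1, put $m=1$ and $z=u_x$. Otherwise put $m=0$ and $z=\mathbf u$. Let $A$ be the multiplier with symbol $A(\xi)=(\xi/\omega(\xi))^m$, and set
$$U=\Lambda u+iu_t,\qquad Z=AU.$$
Then $z$ is obtained from $Z,\bar Z$ by multipliers of order zero, and $F=g(z)\cdot z_x+f(z)$. The equation becomes
$$(\partial_t+i\Lambda)U=AN,\qquad N=iF\ \ (m=0),\qquad N=-\Lambda\Sigma(z)\ \ (m=1).$$

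### Forms

Let $\mathcal S$ be the class of smooth symbols with $|\partial^kp(\xi)|\lesssim_k\langle\xi\rangle^{C_k}$ for every multi-index $k$. For symbols depending on $\lambda$, these bounds are uniform in $\lambda$. Write $\varphi=\int\hat\varphi(\xi)e^{ix\xi}d\xi$, and let a superscript $-$ denote complex conjugation. For signs $\iota\in\{\pm\}^n$ and $p\in\mathcal S$, put
$$T_p(\varphi_1,\dots,\varphi_n)=\int p(\xi)e^{ix\Xi}\prod_j\hat\varphi_j(\xi_j)^{\iota_j}\,d\xi,\qquad \Xi=\sum\iota_j\xi_j,\quad\Omega=\sum\iota_j\omega(\xi_j).$$
A *form of degree $n$* is a finite sum of such operators. The *diagonal* is the set $\xi_1=\dots=\xi_n$.

On inputs with dyadic frequencies $\mu_1,\dots,\mu_n$, Fourier inversion gives
$$T_p=\int\mathcal K(h)\prod_j\varphi_j(x+h_j)^{\iota_j}dh,\qquad \int\langle h\rangle^2|\mathcal K(h)|\,dh\lesssim(\max_j\mu_j)^C.\tag{2.1}$$
We call the last integral the *kernel norm*.

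A form *has $k$ high inputs*, relative to $\lambda$, if at each point of the support of its symbol at least $k$ of the $\langle\xi_j\rangle$ are $\gtrsim\lambda$. This property survives substituting forms for inputs and enlarging the support by a distance $O(1)$.

For equal inputs $\varphi$, with $T_p'$ denoting the differential,
$$\partial_xT_p(\varphi)=T_{i\Xi p}(\varphi),\qquad\partial_tT_p(\varphi)=T_{-i\Omega p}(\varphi)+T_p'(\varphi)\big[(\partial_t+i\Lambda)\varphi\big].\tag{2.2}$$

Write $[\omega](\xi,\eta)=\frac{\omega(\xi)-\omega(\eta)}{\xi-\eta}$, and similarly for other functions. Define
$$\mathfrak g=\int_0^1\!\!\int_0^1\omega''\big(\xi_3+\tau(\xi_4-\xi_3)+\tau'(\xi_2-\xi_3)\big)\,d\tau\,d\tau'.$$
Since $\omega''=\omega^{-3}$, both $\mathfrak g$ and $1/\mathfrak g$ belong to $\mathcal S$. For the signs $(+,-,+,-)$, on $\Xi=0$ we have
$$[\omega](\xi_1,\xi_2)-[\omega](\xi_3,\xi_4)=(\xi_1-\xi_4)\mathfrak g,\qquad\Omega=(\xi_1-\xi_2)(\xi_1-\xi_4)\mathfrak g.\tag{2.3}$$

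**Lemma 2.1.** *Let $p\in\mathcal S$. The decompositions below hold with coefficients in $\mathcal S$ that depend linearly on $p$ and are supported within distance $O(1)$ of $\operatorname{supp}p$.*

*(a) If $p$ vanishes on the diagonal, then $p=\sum_j(\xi_j-\xi_1)p_j$.*

*(b) If $n=3$, or if $n=4$ and $\sum\iota_j\ne0$, then $|\Omega|+|\Xi|\gtrsim\langle\xi\rangle^{-1}$ and $p=-i\Omega b_0+i\Xi b_1$.*

*(c) If $n=5$, then $p=-i\Omega b_0+\sum_j(\xi_j-\xi_1)p_j$.*

*(d) Let $\iota=(+,-,+,-)$. If $p$ vanishes on the diagonal and is invariant under $(\xi_1,\xi_2)\leftrightarrow(\xi_3,\xi_4)$, then*
$$p=-i\Omega b_0+i\Xi b_1+(\xi_1-\xi_2)(\xi_4-\xi_3)p'+(\xi_1-\xi_4)(\xi_2-\xi_3)p''.$$

For equal inputs, the invariance in (d) can always be arranged by symmetrizing.

*Proof.* If real symbols $\ell_i\in\mathcal S$ satisfy $\sum\ell_i^2\gtrsim\langle\xi\rangle^{-C}$ on $\operatorname{supp}p$, we can divide by them: $p=\sum_i\ell_i\cdot\big(\ell_ip/\sum_k\ell_k^2\big)$.

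(a) Cut $p$ off at distance 1 from the diagonal. Use Taylor's formula on the near part, and divide the far part by the $\xi_j-\xi_1$.

(b) If all signs agree, then $|\Omega|\ge n$. Otherwise $\pm(\Omega,\Xi)=\mathbf a-\mathbf b$, where $\mathbf b$ is one of the vectors $(\omega(\xi_j),\xi_j)$ and $\mathbf a$ is the sum of the others. The Minkowski square of $\mathbf b$ is 1 and that of $\mathbf a$ is at least 4. Hence $|\mathbf a-\mathbf b||\mathbf a+\mathbf b|\ge3$. Now divide by $\Omega$ and $\Xi$.

(c) The function $\Omega$ is Lipschitz, and $|\Omega|\ge1$ on the diagonal. Divide by $\Omega$ and the $\xi_j-\xi_1$.

(d) Use the coordinates $\sum\xi_j$, $\Xi$, $y_1=\xi_1-\xi_2-\Xi/2$ and $y_2=\xi_1-\xi_4-\Xi/2$. The two products in (d) equal $y_1^2-\Xi^2/4$ and $y_2^2-\Xi^2/4$. By (2.3), $\Omega-y_1y_2\mathfrak g\in\Xi\mathcal S$. So it suffices to express $p$ in terms of $\Xi,y_1^2,y_1y_2,y_2^2$. The symmetry says that $p$ is even in $y$. Thus Taylor's formula applies near the diagonal. Away from it, divide by $\Xi,y_1^2,y_2^2$. ∎

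### Stokes waves

Fix $\xi\neq0$. Put $\omega_\delta=(\omega^2+\Gamma\delta^2)^{1/2}$, and regard $u^{(1)},u^{(2)}$ as functions of $\theta=\xi x-\omega_\delta t$. By the definition of $\Gamma$, there is a real combination $u^{(3)}$ of $e^{\pm3i\theta}$ such that
$$\delta u^{(1)}+\delta^2u^{(2)}+\delta^3u^{(3)}$$
solves (1.1) up to $O(\delta^4)$. For this *Stokes wave*, $U=2\omega\delta e^{i\theta}+O(\delta^2)$.

Multipliers and forms act on smooth periodic functions through Fourier series. All algebraic identities derived below from the equation therefore apply to the Stokes wave. The error is $O(\delta^4)$ in evolution equations and $O(\delta^5)$ in identities for densities that are at least quadratic.

### A normal form with loss of derivatives

Write $N=N_2+N_3+N_4+N_{\ge5}$, where $N_n$ is the Taylor term of degree $n$, a form in $Z$.

**Lemma 2.2.** *There is a sum $B$ of forms of degrees 2, 3 and 4 such that $V=U+AB(Z)$ and $Y=AV$ satisfy*
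$$(\partial_t+i\Lambda)V=A\mathcal N,\qquad\mathcal N=-iT_q(Y)+\mathcal R_4+\mathcal R_5.$$
*Here:*

- *$T_q$ is cubic with signs $(+,-,+)$, and $q(\xi,\xi,\xi)=\Gamma_0(\xi):=\Gamma/(8\omega^3A^4)$;*
- *$\mathcal R_4$ is a sum of quartic forms in $Z$, each with a factor $\xi_j-\xi_1$;*
- *$\mathcal R_5$ is a finite sum of forms in $Z$ of degree at least 5, and of forms with one input $N_{\ge5}$ and all other inputs $Z$.*

*Proof.* We have $\mathcal N=N+(\partial_t+i\Lambda)B(Z)$. By (2.2), a term $T_b$ of $B$ contributes $T_{i\Phi b}(Z)+T_b'(Z)[A^2N]$, where $\Phi=\omega(\Xi)-\Omega$.

Apply Lemma 2.1(b) with an extra variable $\Xi$ of sign $-$. It gives $|\Phi|\gtrsim\langle\xi\rangle^{-1}$ in degree 2, and in degree 3 when $\sum\iota_j\ne1$. We remove these terms successively. The remaining cubic term is $-iT_q(Z)$, which differs from $-iT_q(Y)$ by forms of degree at least 4.

In degree 4, on the diagonal, $\Phi=\omega(l\xi)-l\omega(\xi)$ with $l$ even, and $\omega(l\xi)^2-l^2\omega(\xi)^2=1-l^2\neq0$. Hence $|\Phi|+\sum|\xi_j-\xi_1|\gtrsim\langle\xi\rangle^{-1}$ everywhere. Dividing by these functions determines the quartic part of $B$ and $\mathcal R_4$.

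Finally, evaluate the equation on the Stokes wave and compare coefficients of $\delta^3e^{i\theta}$. This gives $\Gamma=A^4(2\omega)^3q(\xi,\xi,\xi)$. ∎

The function $\Gamma_0$ is real. Under (D0) or (D1) we have $\Gamma_0\gtrsim\langle\xi\rangle^{-9}$. For (D1) this follows from the explicit formula. For (D0) it holds because $\Gamma$ is a positive Laurent polynomial in $\omega+\xi\in(0,\infty)$, with exponents between $-6$ and $6$.

## 3. The bootstrap

Put $\sigma=s/4$ and $\kappa=s/100$. Define the frequency envelope $d_\lambda$ by
$$\lambda^sd_\lambda=\lambda^{-1/2}+\epsilon^{-1}\sum_\nu\min(\nu/\lambda,\lambda/\nu)^{1/2}\nu^s\|U_\nu(0)\|_{L^2}.$$
Then $\|U_\lambda(0)\|_{L^2}\le\epsilon d_\lambda$, $\sum\lambda^{2s}d_\lambda^2\lesssim1$ and $d_\lambda\ge\lambda^{-s-1/2}$. Also $\lambda^{s-1/2}d_\lambda$ is nonincreasing and $\lambda^{s+1/2}d_\lambda$ is nondecreasing. Below, $\|\cdot\|_p$ is the norm of $L^p(I\times\mathbb R)$.

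**Proposition 3.1.** *There is a large constant $K$ such that the following holds for small $\epsilon$. Let $u$ be an $H^\infty$ solution on $I=[t_0,t_1]$ with $\|U_\lambda(t_0)\|_{L^2}\le2\epsilon d_\lambda$ for all $\lambda$. Assume (D0), (D1), or*

- **(N)** *$\Gamma$ is real, $m=0$, and $|I|\le K^{-4}\epsilon^{-6}$.*

*Suppose that for all $\mu\le\lambda$ and $h\in\mathbb R$,*
$$\|U_\lambda\|_{L^\infty L^2}\le K\epsilon d_\lambda,\tag{E}$$
$$\|Z_\lambda\|_6^3\le K\epsilon^2d_\lambda\lambda^{-\sigma},\tag{S}$$
$$\|\partial_x(U_\lambda\bar U_\mu^h)\|_2\le K\epsilon^2\langle h\rangle\lambda d_\lambda\mu^{-\sigma}.\tag{B}$$
*Then these bounds hold with $K/2$ in place of $K$. Moreover, there are functionals $\mathcal E_\lambda$, independent of $I$, such that on $I$*
$$\big|\mathcal E_\lambda(U)-\|U_\lambda\|_{L^2}^2\big|\lesssim_K\epsilon^3d_\lambda^2,\qquad|\mathcal E_\lambda(U(t))-\mathcal E_\lambda(U(t_0))|\lesssim_K\epsilon^4d_\lambda^2.\tag{3.1}$$

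The proof runs through §6. We choose first a constant $K_1$, used in §6, then $K$, and then the upper bound on $\epsilon$. **Implicit constants are independent of $K$ unless marked with a subscript $K$.**

For products we write
$$\|\varphi_1\cdots\varphi_n\|_*=\sup_{h\in\mathbb R^n}\langle h\rangle^{-1}\|\varphi_1^{h_1}\cdots\varphi_n^{h_n}\|_2.$$
Bernstein's inequality gives $\|U_\lambda\|_\infty\lesssim K\epsilon\lambda^{1/2}d_\lambda$. If $\mu\le\lambda/8$, the product in (B) has frequency about $\lambda$, so
$$\|U_\lambda U_\mu\|_*\lesssim K\epsilon^2d_\lambda\mu^{-\sigma}\qquad(\mu\le\lambda/8).\tag{3.2}$$
For $\nu_1\ge\nu_2\ge\nu_3$ we get
$$\|Z_{\nu_1}Z_{\nu_2}Z_{\nu_3}\|_*\lesssim_K\epsilon^2d_{\nu_1}\nu_2^{-\sigma}.\tag{3.3}$$
Indeed, if $\nu_3\le\nu_1/8$, use (3.2) and put $Z_{\nu_2}$ in $L^\infty$. Otherwise use (S).

### Pointwise majorants

Write $G\prec\varphi_1\cdots\varphi_n$ if
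$$|G(t,x)|\le\int\prod_j|\varphi_j(t,x+h_j)|\,d\pi(h)$$
for a positive measure $\pi$, independent of $(t,x)$, with $\int\langle h\rangle^2d\pi\lesssim1$. Powers on the right stand for repeated factors, translated separately. Sums are read term by term. Define
$$\mathsf H_\lambda=\sum_\nu\min\{(\nu/\lambda)^\kappa,(\nu/\lambda)^{s+1}\}|Z_\nu|,\qquad\mathsf L=\mathsf H_1=\sum_\nu\nu^\kappa|Z_\nu|.$$
For $\nu\ge\lambda$ we have $\mathsf H_\nu\le(\lambda/\nu)^\kappa\mathsf H_\lambda$. In particular $\lambda^C\mathsf H_\lambda\le\mathsf L$.

For frequencies in any order, (3.3) gives the bound $\epsilon^2d_{\nu_1}(\nu_2\nu_3)^{-\sigma/2}$. Summing,
$$\|\mathsf H_\lambda\|_{L^\infty L^2}+\lambda^{-1/2}\|\mathsf H_\lambda\|_\infty\lesssim_K\epsilon d_\lambda,\qquad\|\mathsf H_\lambda\mathsf L\mathsf L\|_*\lesssim_K\epsilon^2d_\lambda.\tag{3.4}$$
Thus $\mathsf L\le1$, so surplus factors $\mathsf L$ may be dropped. Also
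$$G\prec\mathsf H_\lambda^2\mathsf L^4\quad\Longrightarrow\quad\|G\|_1\lesssim_K\epsilon^4d_\lambda^2.\tag{3.5}$$

**Lemma 3.2.** *Let $\lambda\ge2^{20}$ and $P=\chi(D/\lambda)$, with $\chi$ smooth and supported in $1/8\le|\xi|\le8$. Put $z^{lo}=P_{\le2^{-10}\lambda}z$ and $z^{hi}=z-z^{lo}$. If $\varphi$ is smooth and vanishes to order $n\ge1$ at $0$, then*
$$P\varphi(z)\prec\mathsf H_\lambda\mathsf L^{n-1},\qquad P(\varphi(z)z_x)-\varphi(z^{lo})Pz_x\prec\mathsf H_\lambda\mathsf L^n.$$

*Proof.* We have $\partial_x^kz_\nu\prec\nu^kZ_\nu$. Hence $z^{hi}\prec\mathsf H_\lambda$ and $\varphi(z)-\varphi(z^{lo})\prec\mathsf H_\lambda\mathsf L^{n-1}$.

Next, $P\varphi(z^{lo})\prec\lambda^{-s-2}\partial_x^{s+2}\varphi(z^{lo})$. Expand by the chain rule and decompose the differentiated factors dyadically. If $\nu$ is their largest frequency, the resulting term carries a coefficient at most $(\nu/\lambda)^{s+2}$. It has at least $n$ factors, counting the vanishing of the derivative of $\varphi$. Therefore $P\varphi(z^{lo})\prec\mathsf H_\lambda\mathsf L^{n-1}$, which proves the first claim.

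The second expression equals
$$P\big[(\varphi(z)-\varphi(z^{lo}))z_x\big]+[P,\varphi(z^{lo})]z^{hi}_x+P\big[\varphi(z^{lo})z^{lo}_x\big].\tag{3.6}$$
The first term is covered above. By the kernel formula for $P$ and the fundamental theorem of calculus, the commutator is $\prec\partial_x\varphi(z^{lo})\cdot\lambda^{-1}z_x^{hi}\prec\mathsf L^n\mathsf H_\lambda$. In the last term only the part of $\varphi(z^{lo})$ at frequency about $\lambda$ contributes, and we have just bounded that part. ∎

It follows that $P_\nu N_{\ge5}\prec\nu\,\mathsf H_\nu\mathsf L^4$. For bounded $\nu$ this is immediate, since then $\mathsf H_\nu\approx\mathsf L$. Together with (2.1), this shows that a form $T$ of degree $n$ with $k$ high inputs satisfies
$$T(Z,\dots,Z)\prec\lambda^C\mathsf H_\lambda^k\mathsf L^{n-k},\qquad T(N_{\ge5},Z,\dots,Z)\prec\lambda^C\mathsf H_\lambda^k\mathsf L^{n+4-k}.\tag{3.7}$$
Any input $Z$ may be replaced by $Y$, which is a sum of forms in $Z$. In particular,
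$$V_\lambda-U_\lambda\prec\lambda^C\mathsf H_\lambda\mathsf L,\qquad\mathcal N_\lambda\prec\lambda^C\mathsf H_\lambda\mathsf L^2.\tag{3.8}$$

### Blocks

A form in $U$ is a *block* if its symbol vanishes on the diagonal, or if it has degree at least 3 and its diagonal values lie in $A(\xi)^3\mathcal S$. A *double block* is a form with symbol $p\,p'p''$, where $p\in\mathcal S$ and $p',p''$ are block symbols in two complementary groups of variables.

When expanded in $U$, the following are sums of blocks:

- any form of degree at least 3 in $Z$ and $Y$;
- any quadratic form with a factor $\xi_1-\xi_2$ and inputs among $U,Z,V,Y$.

For the second, note that $V-U=AB(Z)$ supplies at least three factors $A$, and that $A(l\xi)/A(\xi)\in\mathcal S$ for each integer $l$.

**Lemma 3.3.** *(i) Translate the inputs of a block by $h=(h_j)$. If it has one high input, its $L^2$ norm is $\lesssim_K\langle h\rangle\epsilon^2\lambda^{C-s}$.*

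*(ii) A double block with two high inputs has $L^1$ norm $\lesssim_K\epsilon^4\lambda^{C-2s}$. With three high inputs the bound is $\epsilon^4\lambda^{C-2s-\sigma}\le\epsilon^4d_\lambda^2$.*

*Proof.* Decompose dyadically and label the frequencies so that $\mu_1\ge\dots\ge\mu_n$. For a block we claim the bound
$$\lesssim_K\langle h\rangle\epsilon^2\mu_1^{C-s}\mu_2^{-\sigma}.\tag{3.9}$$
If $\mu_n\le\mu_1/8$, use (2.1), apply (3.2) to the pair $(1,n)$, and put the other factors in $L^\infty$.

Otherwise all frequencies are comparable. By Lemma 2.1(a), the symbol is
$$\sum_j(\xi_j-\xi_1)p_j+A(\xi_1)A(\xi_2)A(\xi_3)p_0,$$
where the last term is absent if $n=2$. That term is bounded by (S). By (2.1), the other terms are averages of bounded factors times $\partial_x(\varphi\bar\psi)$ or $\varphi\psi_x-\varphi_x\psi$, or their conjugates. Here $\varphi,\psi$ are translated dyadic pieces of $U$. Both expressions are controlled by (B), because
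$$|\varphi\psi_x-\varphi_x\psi|^2=|\partial_x(\varphi\bar\psi)|^2-\partial_x|\varphi|^2\,\partial_x|\psi|^2.$$
This proves (3.9), and (i) follows by summation.

For a double block we claim the bound $\lesssim_K\epsilon^4\mu_1^{C-s}\mu_2^{-s}\mu_3^{-\sigma}$, which sums to (ii). If $\mu_{n-1}\le\mu_2/8$, apply (3.2) to the pairs $(1,n-1)$ and $(2,n)$, with the other factors in $L^\infty$.

Otherwise $\mu_2\approx\dots\approx\mu_{n-1}$. Remove $p$ by (2.1) and apply (3.9) to both groups. One group contains $\mu_1$, and the largest frequency of the other is $\approx\mu_2$. The group not containing $\mu_n$ has second largest frequency $\approx\mu_2$. This proves the claim. ∎

## 4. Currents with a loss of derivatives

Let $M_a$ denote the quadratic form with symbol $a$ and signs $(+,-)$. Put $\mathring a(\xi)=a(\xi,\xi)$.

**Lemma 4.1.** *Let $a\in\mathcal S$ be supported in $\langle\xi_1\rangle\approx\langle\xi_2\rangle\approx\lambda$. There are quartic forms $\rho_a^4,j_a^4$, linear in $a$, with signs $(+,-,+,-)$ and two high inputs, such that*
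$$\rho_a=M_a(V,V)+\rho_a^4(Y),\qquad j_a=M_{a[\omega]}(V,V)+j_a^4(Y)+j_a^\flat,$$
$$j_a^\flat=iM_{a[A]}(\mathcal N,V)-iM_{a[A]}(V,\mathcal N)$$
*satisfy $\|\partial_t\rho_a+\partial_xj_a\|_1\lesssim_K\epsilon^4\lambda^{C-2s}$. On the diagonal, their symbols obey*
$$j_a^4-\omega'\rho_a^4=\tfrac12\Gamma_0\,\mathring a'+\Gamma_1\mathring a,\tag{4.1}$$
*with $\Gamma_1$ independent of $a$. The estimate uses only a fixed number of derivatives of $a$.*

*Proof.* Use (2.2) and the identity $M_a(A\varphi,\psi)-M_a(\varphi,A\psi)=-i\partial_xM_{a[A]}(\varphi,\psi)$. They give
$$\partial_tM_a(V,V)+\partial_x\big(M_{a[\omega]}(V,V)+j_a^\flat\big)=M_a(\mathcal N,Y)+M_a(Y,\mathcal N).$$
The term $-iT_q(Y)$ of $\mathcal N$ contributes $T_Q(Y)$, where
$$Q=-ia(\xi_1-\xi_2+\xi_3,\xi_4)\,q(\xi_1,\xi_2,\xi_3)+ia(\xi_1,\xi_2-\xi_3+\xi_4)\,\overline{q(\xi_2,\xi_3,\xi_4)}.$$
Since $\Gamma_0$ is real, $Q$ vanishes on the diagonal. Symmetrize it, apply Lemma 2.1(d), and set $\rho_a^4=-T_{b_0}$ and $j_a^4=-T_{b_1}$.

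Every term remaining in $\partial_t\rho_a+\partial_xj_a$ has two high inputs. Those coming from $p'$, $p''$ and $\mathcal R_4$ are sums of double blocks. Those coming from $\mathcal R_5$ and $T_{b_0}'(Y)[A^2\mathcal N]$ are $\prec\lambda^C\mathsf H_\lambda^2\mathsf L^4$ by (3.7). Lemma 3.3 and (3.5) give the estimate.

For (4.1), differentiate the decomposition of $Q$ at $\tau=0$ along the line $\xi_1=\xi_3=\xi+\tau$, $\xi_2=\xi_4=\xi-\tau$. Symmetrization does not change $Q$ on this line. There $\Xi=4\tau$ and $\Omega=4\omega'\tau+O(\tau^3)$, and the last two terms of the decomposition are $O(\tau^2)$. Thus
$$4i(b_1-\omega'b_0)=-2i\Gamma_0\,\mathring a'-2i\,\mathring a\operatorname{Re}(\partial_1-\partial_2+\partial_3)q.\qquad∎$$

## 5. Currents with no loss of derivatives

The reflection $x\mapsto-x$ preserves all our hypotheses, so we treat positive frequencies only.

**Proposition 5.1.** *Let $\lambda\ge2^{20}$ and $P=P_\lambda\mathbf 1_{D>0}$. There are real functions $\rho,j$, determined at each time by $U(t)$, such that*
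$$\|\partial_t\rho+\partial_xj\|_1\lesssim_K\epsilon^4d_\lambda^2,$$
$$\rho-|PU|^2\prec\mathsf H'^2\mathsf L,\qquad j-|PU|^2\prec\lambda^{-2}U_\lambda^2+\mathsf H'^2\mathsf L.$$
*Here $\mathsf H'$ is the part of the sum $\mathsf H_\lambda$ with $\nu\ge c_1\lambda$, and $c_1>0$ is absolute.*

*Proof.* Call a function $G$ of $U$ an *expression of order $k$* if its Taylor expansion is $G=G_k+\dots+G_4+G_{\ge5}$, where $G_n$ is a form of degree $n$ in $Z$ and $G_{\ge5}\prec\mathsf L^5$. Call it *tame* if, in addition:

- $G_{\ge5}\prec\mathsf H_\lambda\mathsf L^4$;
- each $G_n$ is a sum of forms whose first input is high and whose kernel norms are $\lesssim(\mu_1/\lambda)^C(\mu_2\cdots\mu_n)^C$.

Such forms are $\prec\mathsf H_\lambda\mathsf L^{n-1}$. So the product of a tame expression of order $k$ and an expression of order $l$ is tame of order $k+l$. This remains true after averaging over translations of the factors against kernels with bounded moments.

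**Step 1: diagonalization.** In this step $P=\chi(D/\lambda)$ may be any multiplier with $\chi$ smooth and supported in $[1/8,8]$. Put $w=Pu$ and
$$F^\natural=PF-g(z^{lo})\cdot Pz_x.$$
This is tame of order 2. To see it, apply (3.6) to each Taylor monomial of $g$. The last term vanishes and the first two are tame forms, by the same kernel computation as in Lemma 3.2. That lemma also bounds the Taylor remainder. The term $Pf(z)$ is treated in the same way.

Let $1+\beta$ and $-1+\alpha$ be the characteristic speeds at $z^{lo}$. Their sum is $-g_1(z^{lo})$ and their product is $-1-g_2(z^{lo})$. The functions $\alpha,\beta$ are real, smooth in $z^{lo}$, and vanish at $0$. They and their first derivatives in $(t,x)$ are expressions of order 1.

Let $\varrho(\xi)=\omega(\xi)-\xi$. Let $r(\xi)=\varrho(\xi)\chi^*(\xi/\lambda)$, where $\chi^*\in C_c^\infty(0,\infty)$ is real and equals 1 on $[1/16,16]$. Define
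$$W=PU+i\alpha w_x=i\big(w_t+(\alpha-1)w_x\big)+r(D)w,$$
$$\mathcal D=\partial_t+(1+\beta)\partial_x+\tfrac12\beta_x+ir(D).$$
Using the equation for $w$, and $r^2+2\xi r=1$ on $\operatorname{supp}\hat w$, we compute
$$\mathcal DW=G:=iF^\natural+i\big(\alpha_t+(1+\beta)\alpha_x\big)w_x+\beta\,r(D)w_x-r(D)(\alpha w_x)+\tfrac12\beta_xW.\tag{5.1}$$
Thus $W$ is tame of order 1 and $G$ is tame of order 2.

From now on $P$ is as in the statement. We write $\tilde w,\tilde W,\tilde G$ for the same objects built from a cutoff equal to 1 on $[1/4,4]$.

**Step 2: low–high quadratic terms.** Splitting $Z=Z^{lo}+Z^{hi}$ in (5.1) gives
$$G_2=T_{p_+}(U,Z)+T_{p_-}(U,Z)+G_2^{hh}.$$
Here $G_2^{hh}$ has two high inputs, the subscript $\pm$ is the sign $\iota_1$, and a sum over $\iota_2$ is understood. By inspection, $p_\pm$ is supported where $\iota_1\xi_1,\Xi\in[\lambda/4,4\lambda]$ and $|\xi_2|\le2^{-9}\lambda$. It satisfies $|\partial_1^k\partial_2^lp_\pm|\lesssim\lambda^{-k}\langle\xi_2\rangle$.

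On this support consider
$$\Phi=\omega(\Xi)-\Omega=\varrho(\Xi)-\iota_1\varrho(\xi_1)-\iota_2\varrho(\xi_2).$$
If $\iota_1=+$, then $\varrho(\Xi),\varrho(\xi_1)\le2/\lambda$, while $\varrho(\xi_2)\ge1/(2\omega(\xi_2))\ge2^7/\lambda$. Hence $|\Phi|\gtrsim\langle\xi_2\rangle^{-1}$. If $\iota_1=-$, then $\Phi\approx\lambda$. So $b_\pm=ip_\pm/\Phi$ satisfy
$$|\partial_1^k\partial_2^lb_+|+\lambda|\partial_1^k\partial_2^lb_-|\lesssim\lambda^{-k}\langle\xi_2\rangle^{C_{kl}}.$$
Put $B_\pm=T_{b_\pm}$. When the second input has frequency $\mu$, the kernels of $B_+$ and $\lambda B_-$ obey, for every $n$,
$$|\mathcal K(h)|\lesssim\mu^{C_n}\lambda\langle\lambda h_1\rangle^{-n}\langle h_2\rangle^{-n}.\tag{5.2}$$

Define $W^\flat=W+B_+(\tilde W,Z)+B_-(U,Z)$. Since $\partial_x+ir(D)=i\Lambda$ on frequencies in $[\lambda/4,4\lambda]$, (2.2) gives
$$\begin{aligned}\mathcal DB_+(\tilde W,Z)+T_{p_+}(U,Z)={}&-T_{p_+}(i\alpha\tilde w_x,Z)+B_+(\tilde G-\tfrac12\beta_x\tilde W,Z)+B_+(\tilde W,A^2N)\\&+\beta B_+(\tilde W,Z_x)+\tfrac12\beta_xB_+(\tilde W,Z)\\&+\big[\beta B_+(\tilde W_x,Z)-B_+(\beta\tilde W_x,Z)\big].\end{aligned}$$
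By (5.2), the first two lines on the right are tame of order 3. In the bracket write
$$\beta(x)-\beta(x+h_1)=-h_1\int_0^1\beta_x(x+\tau h_1)\,d\tau.$$
The kernel $\lambda h_1\mathcal K$ again satisfies (5.2), and $\lambda^{-1}\tilde W_x$ is tame of order 1. So the bracket is also tame of order 3.

Similarly,
$$\mathcal DB_-(U,Z)+T_{p_-}(U,Z)=B_-(iF,Z)+B_-(U,A^2N)+(\beta\partial_x+\tfrac12\beta_x)B_-(U,Z).$$
This is tame of order 3. Indeed, $B_-$ gains a factor $\lambda^{-1}$, and the parts of $\lambda^{-1}F$ and $\lambda^{-1}U_x$ at frequency about $\lambda$ are tame.

We conclude that $W^\flat$ is tame of order 1, and that $\mathcal DW^\flat$ is tame of order 2 with quadratic part $G_2^{hh}$. Directly from the definition, $W^\flat-PU\prec\mathsf H'\mathsf L$.

**Step 3: the density.** Because $\beta$ and $r$ are real,
$$\partial_t|W^\flat|^2+\partial_x\big((1+\beta)|W^\flat|^2+M_{[r]}(W^\flat,W^\flat)\big)=2\operatorname{Re}(\overline{W^\flat}\mathcal DW^\flat)=S_3+S_4+S_5+S_{\ge6}.$$
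Here $S_n$ is a form of degree $n$ in $Z$, and $S_{\ge6}\prec\mathsf H_\lambda^2\mathsf L^4$. The formula $[r]=\int_0^1r'(\tau\xi_1+(1-\tau)\xi_2)d\tau$ shows that $M_{[r]}(\varphi,\psi)\prec\lambda^{-2}\varphi\psi$.

The cubic term $S_3=2\operatorname{Re}(\overline{PU}G_2^{hh})$ has three high inputs.

Each term of $S_4$ and $S_5$ has two distinguished inputs, with dyadic frequencies $\mu_1,\mu_2\ge c_0\lambda$ for an absolute $c_0>0$. Its kernel norms are $\lesssim(\mu_1\mu_2/\lambda^2)^C(\mu_3\cdots\mu_n)^C$. Let $S_n^{low}$ be the part in which all other dyadic frequencies are at most $c_0\lambda/8$. Applying (3.2) to the pairs $(1,3)$ and $(2,4)$ and summing gives
$$\|S_4^{low}\|_1+\|S_5^{low}\|_1\lesssim_K\epsilon^4d_\lambda^2.$$
The rest of $S_4$ and $S_5$ has three high inputs.

**Step 4: terms with three high inputs.** We remove these in order of degree. Whenever Lemma 2.1 produces $b_0$ and $b_1$, we subtract $T_{b_0}(Z)$ from the density and $T_{b_1}(Z)$ from the flux. By (2.2), this creates the new source $-T_{b_0}'(Z)[A^2N]$. It has higher degree and still has three high inputs. By (3.7), its part of degree at least 6 is $\prec\lambda^C\mathsf H_\lambda^3\mathsf L^3\prec\mathsf H_\lambda^2\mathsf L^4$.

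First remove $S_3$ by Lemma 2.1(b). The same lemma removes the quartic terms with $\sum\iota_j\ne0$. Collect the other quartic terms with three high inputs into a single form $T_p(Z)$ with signs $(+,-,+,-)$.

We claim that $p$ vanishes on the diagonal. Evaluate the current density–flux identity on the Stokes wave and average in $\theta$. The left side is a derivative of a periodic function, so its average is zero. The symbols of $S_4^{low}$ vanish on the diagonal. So the right side has average
$$(2\omega A(\xi)\delta)^4\,p(\xi,\xi,\xi,\xi)+O(\delta^5).$$
This proves the claim for $\xi\ne0$, and hence for all $\xi$ by continuity.

Now apply Lemma 2.1(d) to $T_p$, and then Lemma 2.1(c) to the quintic terms with three high inputs. The source that remains consists of:

- $S_4^{low}+S_5^{low}$;
- double blocks with three high inputs;
- terms $\prec\mathsf H_\lambda^2\mathsf L^4$.

By Step 3, Lemma 3.3 and (3.5), its $L^1$ norm is $\lesssim_K\epsilon^4d_\lambda^2$. For a small absolute $c_1$, all corrections made in this step are $\prec\lambda^C\mathsf H'^3\prec\mathsf H'^2\mathsf L$. Taking real parts finishes the proof. ∎

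## 6. Proof of Proposition 3.1

### Step 1: energy

For $\lambda\ge2^{20}$, let $\mathcal E_\lambda$ be $\int\rho\,dx$ from Proposition 5.1 plus its counterpart at negative frequencies. For smaller $\lambda$, let $\mathcal E_\lambda=\operatorname{Re}\int\rho_a\,dx$ with $a=\chi_\lambda\otimes\chi_\lambda$. Then (3.1) follows from Lemma 4.1, Proposition 5.1, (3.4) and (3.8). Hence $\|U_\lambda\|_{L^\infty L^2}\le3\epsilon d_\lambda$, which improves (E).

Define the *size* of a current $(\rho,j)$ to be $\|\rho\|_{L^\infty L^1}+\|\partial_t\rho+\partial_xj\|_1$. With constants now independent of $K$, the currents of §4 have size $\lesssim\epsilon^2\lambda^{C-2s}$, and those of §5 have size $\lesssim\epsilon^2d_\lambda^2$. Differentiating $\iint_{x>y}\rho_1(t,x)\rho_2(t,y)\,dx\,dy$ in time gives
$$\Big|\int_I\!\int(j_1\rho_2-\rho_1j_2)\,dx\,dt\Big|\le2\operatorname{size}(\rho_1,j_1)\operatorname{size}(\rho_2,j_2).\tag{6.1}$$

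### Step 2: the interaction Morawetz identity

Let $\phi=\phi_0^3$, where $\phi_0$ is a real smooth cutoff to $\langle\xi\rangle\approx\lambda$ that equals 1 on $\operatorname{supp}\chi_\mu$ for $\lambda/K_1\le\mu\le\lambda$. Write $V_\phi=\phi(D)V$. Put
$$\mathcal I(\xi_1,\dots,\xi_4)=\frac{\xi_1-\xi_4}{\mathfrak g}\prod_{j=1}^4\phi(\xi_j).$$
By Fourier inversion,
$$\mathcal I=\int\hat{\mathcal I}(y)\,a_y(\xi_1,\xi_2)\,b_y(\xi_3,\xi_4)\,dy,$$
where $a_y,b_y$ are exponentials times slightly wider cutoffs. We have $\int\langle y\rangle^k|\hat{\mathcal I}|\,dy\lesssim\lambda^{C_k}$. Therefore (6.1) shows that
$$J(h)=\int\hat{\mathcal I}(y)\int_I\!\int\big(j_{a_y}\rho_{b_y}^h-\rho_{a_y}j_{b_y}^h\big)\,dx\,dt\,dy$$
is $O(\epsilon^4\lambda^{C-4s})$. We expand $J(h)$ into four kinds of terms.

*(i) Two quadratic factors.* By (2.3), the symbol on $\Xi=0$ is $(\xi_1-\xi_4)(\xi_2-\xi_3)\prod\phi(\xi_j)$. So this contribution is exactly $\|\partial_x(V_\phi\bar V_\phi^h)\|_2^2$.

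*(ii) No quadratic factor.* By (3.4), (3.7) and (3.8), each of $\rho^4,j^4,j^\flat$ has $L^2$ norm $\lesssim_K\epsilon^3\lambda^{C-2s}$. These products contribute $O_K(\epsilon^6\lambda^{C-4s})$.

*(iii) A quadratic factor times $j^\flat$.* This is the integral of a quartic form with one input $\mathcal N$ and three inputs $V$, some translated by $h$. All inputs have frequency about $\lambda$. On $\Xi=0$ the symbol contains the factor $\xi_1-\xi_4=\xi_2-\xi_3$. Use the version that does not involve the input $\mathcal N$. That pair is a sum of blocks, so Lemma 3.3(i) bounds it in $L^2$. Put $\mathcal N$ in $L^2$ and the last $V$ in $L^\infty$. The result is $O_K(\langle h\rangle\epsilon^5\lambda^{C-3s})$.

*(iv) A quadratic factor times $\rho^4$ or $j^4$.* Call the sum of these terms $J_6(h)$.

For small $\epsilon$ we have shown
$$\Big|\,\|\partial_x(V_\phi\bar V_\phi^h)\|_2^2+J_6(h)\Big|\lesssim\langle h\rangle\epsilon^4\lambda^{C-3s}.\tag{6.2}$$

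### Step 3: the $L^6$ bound

We prove
$$\|Z_\lambda\|_6^3\lesssim\epsilon^2\lambda^{C-3s/2},\tag{6.3}$$
which improves (S) when $K$ is large.

*Case (N).* Apply $\|\varphi\|_{L^3}^3\lesssim\|\varphi\|_{L^1}^{5/3}\|\varphi_x\|_{L^2}^{4/3}$ to $\varphi=|U_\lambda|^2$. By Step 1 and (B),
$$\|U_\lambda\|_6^6\lesssim|I|^{1/3}\|U_\lambda\|_{L^\infty L^2}^{10/3}\|\partial_x|U_\lambda|^2\|_2^{4/3}\lesssim\epsilon^4\lambda^{-3s}.$$

*Cases (D0) and (D1).* In $\partial_hJ_6(h)$, move the derivative onto the quadratic factor, which becomes a sum of blocks. Lemma 3.3(i) and the $L^2$ bounds in (ii) give
$$|J_6(h)-J_6(0)|\lesssim_K|h|\epsilon^5\lambda^{C-3s}.$$

Next, $J_6(0)=\iint T_p(V,V,Y,Y,Y,Y)$ with alternating signs. The two inputs $V$ have frequency about $\lambda$, and at least two of the others are high. In computing the diagonal value of $p$ from (4.1), the $\Gamma_1$ terms cancel. What remains is
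$$\tfrac12\Gamma_0\int\hat{\mathcal I}\,(\mathring a_y'\mathring b_y-\mathring a_y\mathring b_y')\,dy=\tfrac12\Gamma_0\,(\partial_\xi-\partial_\eta)\mathcal I(\xi,\xi,\eta,\eta)\big|_{\eta=\xi}=\Gamma_0\,\omega^3\phi^4.$$

Put $\psi=(\Gamma_0\omega^{3-4m})^{1/6}\phi_0^2$ and $V_\psi=\psi(D)V$. The lower bound on $\Gamma_0$ gives $\psi\in\mathcal S$. Since $D^mV_\psi=\psi(D)\Lambda^mY$, the density $|V_\psi|^2|D^mV_\psi|^4$ is a form of the same type as $T_p$, with the same diagonal values.

In the integral of their difference, eliminate $\xi_1$ using $\Xi=0$. We obtain the integral of a frequency-localized $V$ times a quintic form in $(V,Y,Y,Y,Y)$ whose symbol vanishes on the diagonal. By Lemma 2.1(a), this quintic form is a sum of double blocks with two high inputs. Put the first factor in $L^\infty$ and use Lemma 3.3(ii). The difference is $O_K(\epsilon^5\lambda^{C-3s})$.

Thus (6.2) becomes
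$$\|\partial_x(V_\phi\bar V_\phi^h)\|_2^2+\iint|V_\psi|^2|D^mV_\psi|^4\lesssim\langle h\rangle\epsilon^4\lambda^{C-3s}.\tag{6.4}$$
When $m=1$, integration by parts and Bernstein's inequality give, for $\varphi=V_\psi$,
$$\|\varphi_x\|_6^6\le5\iint|\varphi||\varphi_x|^4|\varphi_{xx}|\lesssim\lambda\|\varphi\varphi_x^2\|_2\|\varphi_x\|_6^3.$$
So for both values of $m$ we obtain $\|D^mV_\psi\|_6^3\lesssim\epsilon^2\lambda^{C-3s/2}$. Inverting $\psi\omega^m$ on $\operatorname{supp}\chi_\lambda$ gives the same bound for $Y_\lambda$. Finally, by (3.8),
$$\|Z_\lambda-Y_\lambda\|_6\lesssim\lambda^C\|\mathsf H_\lambda\|_\infty\|\mathsf L\|_6\lesssim_K\epsilon^{5/3}\lambda^{C-s}.$$
This proves (6.3).

*Two consequences.* Repeat the proof of (3.3), and of (3.9) for $n\ge3$, using (6.3) in place of (S). Each use of (B) there comes with a factor in $L^\infty$ whose frequency is comparable to the second largest one. Its extra power of $\epsilon$ absorbs the dependence on $K$. So both estimates hold with constants independent of $K$, and with $-\sigma$ replaced by $C-s/2$. We conclude:

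- A translated block of degree at least 3 with two high inputs has $L^2$ norm $\lesssim\langle h\rangle\epsilon^2\lambda^{C-3s/2}$.
- For frequencies in any order, $\|Z_{\nu_1}Z_{\nu_2}Z_{\nu_3}\|_*\lesssim\epsilon^2d_{\nu_1}\nu_2^{-2s/5}\nu_3^{-2\kappa}$. Summing gives
$$\|\mathsf H_\lambda\mathsf H_\mu\mathsf L\|_*\lesssim\epsilon^2d_\lambda\mu^{-2s/5}.\tag{6.5}$$

### Step 4: the bound (B) for $\lambda/K_1\le\mu\le\lambda$

In case (N) we have $V=Y$, so the integrand of $J_6$ is majorized by translates of $\lambda^C\mathsf H_\lambda^4\mathsf L^2$. By (6.5), $|J_6(h)|\lesssim\langle h\rangle^2\epsilon^4\lambda^{C-14s/5}$. Use this in (6.2), and use (6.4) in the other two cases. In all cases,
$$\|\partial_x(V_\phi\bar V_\phi^h)\|_2\lesssim\langle h\rangle\epsilon^2\lambda^{C-7s/5}.$$
Since $V_\lambda$ and $V_\mu$ are averages of translates of $V_\phi$, the same bound holds for $\partial_x(V_\lambda\bar V_\mu^h)$. This differs from $\partial_x(U_\lambda\bar U_\mu^h)$ by translated blocks of degree at least 3 with two high inputs, which we bounded in Step 3. As $7s/5-C>s+\sigma$, this improves (B) for $K$ large in terms of $K_1$.

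### Step 5: the bound (B) for $\mu<\lambda/K_1$

Take $K_1\ge\max(2^{20},8/c_1)$, and let $(\rho,j)$ be the current of Proposition 5.1. Apply Lemma 4.1 at frequency $\mu$ with
$$a=\tfrac12\big(\omega(\xi_1)\omega(\xi_2)+\xi_1\xi_2+1\big)\chi_\mu(\xi_1)\chi_\mu(\xi_2).$$
Then $a[\omega]=\frac12\big(\xi_1\omega(\xi_2)+\omega(\xi_1)\xi_2\big)\chi_\mu(\xi_1)\chi_\mu(\xi_2)$, and hence
$$M_a(U,U)-M_{a[\omega]}(U,U)=\tfrac12|(\Lambda-D)U_\mu|^2+\tfrac12|U_\mu|^2.$$
Both quadratic forms are $\prec\mu^2U_\mu^2$. By (3.7) and (3.8), the differences $\rho_a-M_a(U,U)$ and $j_a-M_{a[\omega]}(U,U)$ are
$$\prec\mu^C\big(U_\mu\mathsf H_\mu\mathsf L+\mathsf H_\mu^2\mathsf L^2\big).$$

Apply (6.1) to $(\rho,j)$ and $(\rho_a^h,j_a^h)$. The main term of the integrand is at least $\frac12|PU|^2|U_\mu^h|^2$. Using the pointwise bounds of Proposition 5.1 for the other terms, we get
$$\begin{aligned}\langle h\rangle^{-2}\|PU\cdot U_\mu^h\|_2^2\lesssim{}&\epsilon^4d_\lambda^2\mu^{C-2s}+(\mu/\lambda)^2\|U_\lambda U_\mu\|_*^2+\mu^C\|\mathsf H'\mathsf H_\mu\mathsf L\|_*^2\\&+\mu^C\|\mathsf H'U_\mu\|_*\big(\|\mathsf H'\mathsf H_\mu\mathsf L\|_*+\|\mathsf H'U_\mu\mathsf L\|_*\big).\end{aligned}$$
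The implicit constant here is independent of $K_1$.

Put $X=K\epsilon^2d_\lambda\mu^{-\sigma}$. By (3.2), the two-factor norms are $\lesssim X$, uniformly in $K_1$.

The three-factor norms are $\lesssim\epsilon^2d_\lambda\mu^{-2s/5}$. This follows from (6.5), since $U_\mu\prec\mathsf H_\mu$ when $\mu>1$. For $\|\mathsf H'U_1\mathsf L\|_*$, use instead (3.2) and $\|\mathsf L\|_\infty\lesssim_K\epsilon$. Therefore
$$\langle h\rangle^{-2}\|PU\cdot U_\mu^h\|_2^2\le\big(C_0K_1^{-2}+C_1K^{-1}\big)X^2,$$
where $C_0$ is independent of $K_1$ and $K$, and $C_1$ is independent of $K$.

The same holds at negative frequencies, and $\|\partial_x(U_\lambda\bar U_\mu^h)\|_2\le3\lambda\|U_\lambda U_\mu^h\|_2$. Choosing $K_1$ large, and then $K$ large, improves (B). This completes the proof of Proposition 3.1. ∎

## 7. Proofs of the main results

We use the classical local theory [K], [Hö, Ch. VI]. For small data, (1.1) has a unique local solution in $C_t(H^{s+1}\times H^s)$. It depends continuously on the data, lies in $H^\infty$ if the data do, and continues as long as its norm stays small.

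The truncated data $P_{\le\nu}U(0)$ obey the same envelope bound as $U(0)$. So it suffices to prove uniform estimates for $H^\infty$ solutions and pass to the limit. By time reversal, which preserves our hypotheses, we may take $t\ge0$.

For an $H^\infty$ solution, the best constant in (E), (S), (B) on $[t_0,t_1]$ is continuous in $t_1$. This is because $U_\lambda$ decays faster than any power of $\lambda$, while $d_\lambda\ge\lambda^{-s-1/2}$. The best constant is at most 2 when $t_1=t_0$. By Proposition 3.1 and continuity, the solution exists and satisfies (E), (S), (B) on every interval allowed in that proposition.

**Proof of Theorem 1.** Every interval is allowed, so the solution is global, and (E) gives the Sobolev bound. The inequality $\|\varphi\|_{L^\infty}^3\lesssim\|\varphi\|_{L^1}\|\varphi_x\|_{L^2}^2$ gives
$$\|U_\lambda\|_{L^6L^\infty}^6\lesssim\|U_\lambda\|_{L^\infty L^2}^2\|\partial_x|U_\lambda|^2\|_2^2\lesssim_K\epsilon^6\lambda^{2-9s/2}.\tag{7.1}$$
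Summing in $\lambda$ proves (1.2). The function $t\mapsto\|U(t)\|_{L^\infty}$ is Lipschitz and belongs to $L^6$, so it tends to zero. Interpolation with the $H^s$ bound gives the decay in $W^{s-1,\infty}$. ∎

**Proof of Theorem 2.** Apply case (N) on successive intervals of length $K^{-4}\epsilon^{-6}$. The functionals in (3.1) are the same on each interval, so their increments add. After $n$ intervals,
$$\|U_\lambda\|_{L^2}^2\le(1+C_K\epsilon+C_Kn\epsilon^2)\,\epsilon^2d_\lambda^2.$$
For $n\le c\epsilon^{-2}$ this is at most $4\epsilon^2d_\lambda^2$, so the iteration continues. We reach a time comparable to $\epsilon^{-8}$, and (7.1) holds on each interval. ∎

**Proof of Corollary 3.** The map $y=x-E(0,x)$ is a diffeomorphism. Put $u(0,y)=E(0,x)$ and $u_t(0,y)=v(0,x)$, and solve
$$u_{tt}+u=-\partial_y\,p\big((1+u_y)^{-1}\big).$$
This is (1.1) with $F=\partial_y\Sigma(u_y)$ and $\Sigma(z)=p(1)-p((1+z)^{-1})-z$. One computes
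$$\Sigma'''(0)=p'''(1)+6p''(1)+6,$$
which equals $(\gamma+1)(\gamma+2)$ for $p=n^\gamma/\gamma$. So (D1) holds.

Define $x=y+u(t,y)$, $n=(1+u_y)^{-1}$, $v=u_t$ and $E=u$. These functions solve the Euler–Poisson system with the given data. Both changes of variable are close to the identity in $H^{s+1}$, so they preserve the norms involved up to constants. The corollary now follows from Theorem 1. ∎

## References

- **[D1]** J.-M. Delort, Sur le temps d'existence pour l'équation de Klein–Gordon semi-linéaire en dimension 1, *Bull. Soc. Math. France* 125 (1997).
- **[D2]** J.-M. Delort, Existence globale et comportement asymptotique pour l'équation de Klein–Gordon quasi linéaire à données petites en dimension 1, *Ann. Sci. École Norm. Sup.* 34 (2001), 1–61.
- **[GHZ]** Y. Guo, L. Han, J. Zhang, Absence of shocks for 1D Euler–Poisson system, arXiv:1502.00398.
- **[Hö]** L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997.
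- **[HTY]** F. Hou, F. Tao, H. Yin, Almost global solutions of 1D nonlinear Klein–Gordon equations with small weakly decaying initial data, arXiv:2309.16213.
- **[HY]** F. Hou, H. Yin, Long time solutions of quasilinear Klein–Gordon equations with small weakly decaying initial data, arXiv:2302.10384.
- **[HIT]** H. Huang, M. Ifrim, D. Tataru, Enhanced lifespan bounds for 1D quasilinear Klein–Gordon flows, arXiv:2602.08055.
- **[HITW]** J. Hunter, M. Ifrim, D. Tataru, T. K. Wong, Long time solutions for a Burgers–Hilbert equation via a modified energy method, *Proc. Amer. Math. Soc.* 143 (2015).
- **[IPT]** M. Ifrim, B. Pineau, D. Tataru, Rough global solutions for 3D gravity waves with nonlocalized data, arXiv:2611.36584.
- **[IT1]** M. Ifrim, D. Tataru, Global solutions for 1D cubic defocusing dispersive equations: Part I, arXiv:2205.12212.
- **[IT2]** M. Ifrim, D. Tataru, Long time solutions for 1D cubic dispersive equations, Part II: the focusing case, *Vietnam J. Math.* (2024).
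- **[IT3]** M. Ifrim, D. Tataru, Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schrödinger flow, *Invent. Math.* (2025), 221–304.
- **[IT4]** M. Ifrim, D. Tataru, Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations, arXiv:2410.10052.
- **[K]** T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, *Arch. Rational Mech. Anal.* 58 (1975).
- **[KT]** M. Keel, T. Tao, Small data blow-up for semilinear Klein–Gordon equations, *Amer. J. Math.* 121 (1999).
- **[MTT]** K. Moriyama, S. Tonegawa, Y. Tsutsumi, Almost global existence of solutions for the quadratic semilinear Klein–Gordon equation in one space dimension, *Funkcial. Ekvac.* 40 (1997).
- **[PV]** F. Planchon, L. Vega, Bilinear virial identities and applications, *Ann. Sci. École Norm. Sup.* 42 (2009).
- **[Sh]** J. Shatah, Normal forms and quadratic nonlinear Klein–Gordon equations, *Comm. Pure Appl. Math.* 38 (1985).
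- **[St]** A. Stingo, Global existence and asymptotics for quasi-linear one-dimensional Klein–Gordon equations with mildly decaying Cauchy data, *Bull. Soc. Math. France* 146 (2018), 155–213.
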